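# Rate-One Non-Malleable Secret Sharing: Linear Schemes under Joint Tampering

Claude

*Autonomous unpublished manuscript*

**Abstract.** An explicit code is constructed that makes every linear secret sharing scheme of characteristic two non-malleable at no asymptotic cost in share size. A $k$-bit secret is encoded into $k+o(k)$ bits, and the codeword is shared by the unmodified scheme. Privacy remains perfect. Non-malleability holds, with error $2^{-k^{\Omega(1)}}$, against two computationally unbounded and possibly overlapping unauthorized coalitions that together rewrite all the shares used in reconstruction. In particular, every threshold structure has an efficient non-malleable scheme with shares of $k+o(k)$ bits, which is optimal. The best earlier schemes have shares of about $4k$ bits and allow only independent tampering. The guarantee persists when the coalitions exchange $k^{\Omega(1)}$ bits.

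## I. Introduction

A key that is too valuable to store on one server is commonly divided among several by secret sharing [1], [2]. The schemes in use are linear, which makes them short and easy to compute with. Linearity also makes them malleable. A server that adds a constant to its share adds a known constant to the reconstructed key, without learning anything about that key.

Goyal and Kumar [3] introduced *non-malleable secret sharing* to exclude such attacks, building on the non-malleable codes of Dziembowski, Pietrzak, and Wichs [4]. Even if every share is rewritten, reconstruction must return either the original secret or a value unrelated to it. Under *independent* tampering, each share is rewritten separately. Under *joint* tampering, groups of parties pool their shares first. Schemes are known for thresholds [3] and for general access structures [5], [6].

Much of the later work concerns the size of the shares. Badrinarayanan and Srinivasan [7] obtained the first rate that does not vanish with the secret length $k$. Srinivasan and Vasudevan [8] reduced the shares to about $11k$ bits, and Chandran, Kanukurthi, Obbattu, and Sekar [9] to about $4k$ bits. These results are for independent tampering and exclude the smallest thresholds. For joint tampering, the information-theoretic constructions known to us [3], [10], [11] have vanishing rate, while high rates have been obtained under computational assumptions [12]. Ordinary threshold schemes need only $k$ bits per share.

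This leaves open whether non-malleability has any inherent cost in rate. We show that it has none for any scheme that is linear over a field of characteristic two. We construct one code of rate approaching one, independent of the access structure and the number of parties, whose codewords can be shared by any such scheme. The code hides the message behind a linear hash function with a short, non-malleably stored seed. Its decoder accepts only if the hash value lies in the norm-one subgroup of a finite field. That subgroup is large but contains no large sumset, so an accepted forgery must be essentially the work of one coalition, and one coalition knows nothing about the secret.

Several ingredients come from earlier work. Encoding before linear sharing was used against additive errors by Cramer, Dodis, Fehr, Padró, and Wichs [13], and against affine tampering by Lin, Cheraghchi, Guruswami, Safavi-Naini, and Wang [14]. Protecting a short key that supplies an extractor seed and an authentication key is the method of [15], [16]. Encoding by inverting a seeded extractor appears in [17]. We use the non-malleable extractor of Chattopadhyay and Li [11], the linear extractor of Raz, Reingold, and Vadhan [18], and the norm-graph theorem of Kollár, Rónyai, and Szabó [19]. Our contribution is the sumset test on the hash value, and the analysis showing that it gives rate one for all these schemes at once.

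Section II defines the problem and reduces it to a coding problem. Section III describes hashing with a protected seed and shows that this method alone cannot reach rate one. Section IV presents the code and the main results, Section V treats coalitions that communicate, and Section VI concludes. The longer proofs are in the appendices.

Bit strings are vectors over $\mathbb F_2$. We write $[n]=\{1,\dots,n\}$ and $c_U=(c_i:i\in U)$. Statistical distance is denoted by $\Delta(\cdot,\cdot)$, and logarithms are binary.

## II. Secret Sharing under Tampering

A *linear scheme* for $m$-bit secrets is an $\mathbb F_2$-linear map $\mathrm{Sh}(z,\xi)=(c_1,\dots,c_n)$, with $\xi$ a uniform random string, such that

- for every authorized set $T$, a linear map $\mathrm{Rec}_T$ recovers $z$ from $c_T$, and
- for every unauthorized set $U$, the distribution of $c_U$ does not depend on $z$.

Any scheme that is linear over a field of characteristic two has this form. As is customary, an authorized set reconstructs from a fixed minimal authorized subset, so we take $T$ to be minimal.

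A *code* consists of a randomized encoder $\mathrm{Enc}:\mathbb F_2^k\to\mathbb F_2^m$ and a decoder $\mathrm{Dec}:\mathbb F_2^m\to\mathbb F_2^k\cup\{\bot\}$ such that $\mathrm{Dec}(\mathrm{Enc}(u))=u$ always. The *composed scheme* shares $\mathrm{Enc}(u)$ by $\mathrm{Sh}$ and reconstructs by $\mathrm{Dec}\circ\mathrm{Rec}_T$. It inherits perfect correctness and perfect privacy.

A *joint attack* specifies $T$ and two unauthorized sets $U_1,U_2$. It replaces each share $c_i$, $i\in T$, by an arbitrary function of $c_{U_1}$ or an arbitrary function of $c_{U_2}$. This includes the following models.

- *Independent tampering.* If $|T|\ge2$, take $U_1=\{i\}$ and $U_2=T\setminus\{i\}$ for some $i\in T$.
- *Tampering by groups.* Divide $T$ into two or more groups of any sizes. Take $U_1$ to be one group and $U_2$ the union of the others.
- *Overlapping coalitions.* The sets $U_1,U_2$ may intersect and may contain parties outside $T$. For threshold $t$, each may have $t-1$ members.

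The scheme is *non-malleable with error $\epsilon$* if every joint attack has a distribution $\mathcal D$ on $\mathbb F_2^k\cup\{\bot,\mathsf{same}\}$ with the following property. For every $u$, the reconstructed value is within distance $\epsilon$ of a sample from $\mathcal D$ in which $\mathsf{same}$ is replaced by $u$.

The access structure can be removed from the problem. In an *additive attack* $(f_1,f_2)$ on a code, $Z=\mathrm{Enc}(u)$ is split as $Z_1+Z_2$, with $Z_1$ uniform and independent of $Z$. The decoder receives
$$Z'=f_1(Z_1)+f_2(Z_2),$$
where $f_1,f_2:\mathbb F_2^m\to\mathbb F_2^m$ are arbitrary. Define the outcome
$$O_u=\begin{cases}\mathsf{same},&Z'=Z,\\ \mathrm{Dec}(Z'),&Z'\ne Z.\end{cases}$$
The code *resists additive attacks with error $\epsilon$* if every attack has a distribution $\mathcal D$ with $\Delta(O_u,\mathcal D)\le\epsilon$ for all $u$. Both definitions extend to attacks with shared randomness by averaging $\mathcal D$. The following reduction is proved in Appendix A.

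**Proposition 1.** *If a code resists additive attacks with error $\epsilon$, then its composition with any linear scheme is non-malleable with error $\epsilon$.*

*Remark 1.* A non-malleable code for two split states [4] does not suffice here. Its decoder sees the two states separately, whereas ours sees only their sum. Sharing both states of such a code would at least double the share size, since its rate is at most $1/2$ [20], and it would expose both states to both coalitions' modifications.

## III. Hashing with a Protected Seed

### A. Two Extractors

The first tool is a family of linear hash functions whose value stays hidden under a leakage much longer than the seed. It follows from [18]; see Appendix B.

**Lemma 1.** *There is a constant $C$ such that the following holds for all large $\lambda$. Suppose that $m_V\ge\lambda^5$ and $m_V+b\le2^\lambda$, and put*
$$\sigma=C\lambda^3,\qquad m_W=m_V+\lceil m_V/\lambda\rceil+b+\lambda+3 .$$
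*There are polynomial-time computable surjective linear maps $E_s:\mathbb F_2^{m_W}\to\mathbb F_2^{m_V}$, $s\in\mathbb F_2^\sigma$, such that, for independent uniform $s,W,V$ and every function $L$ with at most $2^b$ values,*
$$\Delta\big((s,E_sW,L(W)),\,(s,V,L(W))\big)\le2^{-\lambda}.$$

The second tool generates a short key that stays secret when its sources are tampered with. It follows from [11]; see Appendix C.

**Lemma 2.** *There is a constant $\delta\in(0,1]$ such that the following holds for all large $N$. Let $\rho=\lfloor N^\delta/5\rfloor$ and $r\le\rho$. There is a polynomial-time function $\mathrm{nm}:\mathbb F_2^N\times\mathbb F_2^N\to\mathbb F_2^r$ with the following property. Let $X_1,X_2$ be independent and uniform, let $Y_i\in\mathbb F_2^{2N}$ be any function of $X_i$, and put*
$$K'=\begin{cases}\mathsf{same},&Y_1+Y_2=(X_1,X_2),\\ \mathrm{nm}(Y_1+Y_2),&\text{otherwise}.\end{cases}\tag{1}$$
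*Then, for every event $\mathcal R=\{X_1\in\mathcal A_1,\,X_2\in\mathcal A_2\}$ and all $\kappa,\kappa'$,*
$$\big|\Pr[\mathcal R,\ \mathrm{nm}(X_1,X_2)=\kappa,\ K'=\kappa']-2^{-r}\Pr[\mathcal R,\ K'=\kappa']\big|\le5\cdot2^{-\rho}.\tag{2}$$

We also use polynomial authentication. Cut $w\in\mathbb F_2^{m_W}$ into elements $w^{(1)},w^{(2)},\dots$ of $\mathbb F_{2^\lambda}$, padding with zeros, and put $h_\alpha(w)=\sum_{j\ge1}w^{(j)}\alpha^j$. This map is linear in $w$. For uniform $\alpha$,
$$\Pr[h_\alpha(w)=y]\le m_W2^{-\lambda}\qquad\text{for all }w\ne0\text{ and all }y.\tag{3}$$

### B. The Plain Construction and Its Limitation

Take $r=\sigma+2\lambda$, and let $\varphi:\mathbb F_2^k\to\mathbb F_2^{m_V}$ be an injection.

*Encoding.* Draw $X_1,X_2$ uniformly and parse $K=\mathrm{nm}(X_1,X_2)$ as $(s,\alpha,\beta)\in\mathbb F_2^\sigma\times\mathbb F_{2^\lambda}^2$. Draw $W$ uniformly from the coset $E_s^{-1}(\varphi(u))$. Output
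$$Z=(W,X_1,X_2,\tau),\qquad \tau=h_\alpha(W)+\beta .\tag{4}$$

*Decoding.* Given $(w,x_1,x_2,\tau)$, compute $(s,\alpha,\beta)=\mathrm{nm}(x_1,x_2)$. Output $u$ if $\tau=h_\alpha(w)+\beta$ and $E_sw=\varphi(u)$. If there is no such $u$, output $\bot$.

The obvious choice is $m_V=k$ with $\varphi$ the identity. It fails because an attacker can keep $W$ and install a key of its own.

**Proposition 2.** *If $m_V=k$ and $\varphi$ is the identity, the error against additive attacks is at least $1-2^{-2N}-2^{\sigma+m_W-2k}$.*

*Proof.* Fix $x^*\in\mathbb F_2^{2N}$ with $\mathrm{nm}(x^*)=(s^*,\alpha^*,\beta^*)$. Since $h_{\alpha^*}$ is linear, an additive attack can produce $Z'=(W,x^*,h_{\alpha^*}(W)+\beta^*)$, which decodes to $E_{s^*}W$. Let $\mathcal T_u$ be the set of values that this can take for message $u$. Each value belongs to $\mathcal T_u$ for at most $2^{\sigma+m_W-k}$ messages, one for each choice of $s$ and of a preimage $W$ under $E_{s^*}$. Hence, for any $\mathcal D$, some $u$ has $\mathcal D(\mathcal T_u)\le2^{\sigma+m_W-2k}$. On the other hand, $O_u\in\mathcal T_u$ unless $(X_1,X_2)=x^*$. ∎

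With a short seed, the plain construction therefore needs $W$ to be about twice as long as the message.

## IV. Coding through the Norm-One Subgroup

In the attack of Proposition 2, each of the two attackers contributes a highly random summand to the tampered hash value. We now choose $\varphi$ so that such sums are rejected.

### A. A Large Set without Sumsets

Let $d\ge2$, $a=\lceil k/(d-1)\rceil$, $q=2^a$, and $m_V=ad$. Identify $\mathbb F_2^{m_V}$ with $\mathbb F_{q^d}=\mathbb F_2(\omega)$, which can be constructed in polynomial time [21]. Define
$$S=\{v\in\mathbb F_{q^d}:v^{1+q+\dots+q^{d-1}}=1\}.$$
Pad $u$ to $(u_1,\dots,u_{d-1})\in\mathbb F_q^{d-1}$, and put
$$\varphi(u)=\zeta^{\,q-1},\qquad\zeta=1+u_1\omega+\dots+u_{d-1}\omega^{d-1}.\tag{5}$$
The elements $1,\omega,\dots,\omega^{d-1}$ form a basis over $\mathbb F_q$, so $\zeta\neq0$ and $\varphi(u)\in S$. For $v=\varphi(u)$, the solutions of the $\mathbb F_q$-linear equation $x^q=vx$ are exactly the $\mathbb F_q$-multiples of $\zeta$. Thus $\varphi$ is injective, and linear algebra inverts it and recognizes its image.

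The next lemma is derived from [19] in Appendix D.

**Lemma 3.** *Let $V_1,V_2$ be independent random elements of $\mathbb F_{q^d}$, and let $\mathcal L_i=\{v:\Pr[V_i=v]\le\theta\}$. Then*
$$\Pr[V_1\in\mathcal L_1,\ V_2\in\mathcal L_2,\ V_1+V_2\in S]\le2d\,\theta^{1/d}.$$

### B. The Code

We use the encoder (4) with the map (5). The parameters are fixed in the following order:

- $\lambda=\lceil k^{\delta/6}\rceil$ and $d=\lceil\sqrt\lambda\,\rceil$, which determine $m_V$;
- $\sigma=C\lambda^3$ and $r=\sigma+2\lambda$;
- $N$ is the least integer for which $\rho\ge2r+3\lambda+4$;
- $b=2N+4\lambda+1$, which determines $m_W$.

Then $N=O(\lambda^{3/\delta})=O(\sqrt k)$, and the hypotheses of Lemmas 1 and 2 hold for large $k$. The code length is
$$m=m_W+2N+\lambda=k+O(k/\sqrt\lambda).\tag{6}$$

Here is the idea of the analysis. If the attack leaves $(X_1,X_2)$ unchanged, the tag detects any other change. Otherwise the new key is almost independent of $s$. The two shares of $W$ range independently over two cosets of $\ker E_s$, so Lemma 3 forces one attacker's contribution to the new hash value to be concentrated on its coset.

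That attacker does not know $s$. Its contribution must therefore be concentrated on the whole space as well, and so it has a short description. The outcome is then a function of one attacker's share and a short leakage from the other's. By Lemma 1, these reveal almost nothing about $u$.

Appendix E makes this precise and bounds the error by
$$(2m_W+37)\,2^{-\lambda}+2d\,2^{-(\lambda-2)/d}.\tag{7}$$
A uniform word passes the tag test with probability $2^{-\lambda}$. Taking $c=\delta/13$ in (6) and (7) gives the following.

**Theorem 1.** *There is a constant $c>0$ such that, for all large $k$, there is a code with polynomial-time encoding and decoding and length $m\le k+k^{1-c}$ that resists additive attacks with error $2^{-k^c}$. A uniform word decodes to $\bot$ with probability at least $1-2^{-k^c}$.*

### C. Non-Malleable Secret Sharing at Rate One

Proposition 1 and Theorem 1 give our main result.

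**Theorem 2.** *Let $k$ be large and let $m\le k+k^{1-c}$ be as in Theorem 1. Every linear scheme for $m$-bit secrets yields a scheme for $k$-bit secrets with the same access structure and the same share sizes. The new scheme has perfect correctness and privacy, and it is non-malleable against joint attacks with error $2^{-k^c}$. Sharing and reconstruction take $\mathrm{poly}(k)$ additional time.*

*In particular, for all $2\le t\le n<2^k$, there is such a $t$-out-of-$n$ scheme with shares of at most $k+k^{1-c}$ bits.*

The threshold scheme is obtained from Shamir's scheme over $\mathbb F_{2^m}$. Its share size is asymptotically optimal, since perfect privacy alone requires $k$ bits per share [22]. For any access structure, running independent copies of a fixed linear scheme shows that its ratio of share size to secret size is retained as $k\to\infty$.

*Remark 2.* Neither the error nor the added running time depends on $n$ or on the number of minimal authorized sets.

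*Remark 3.* The special case $n=t=2$ is a split-state code of rate approaching $1/2$. This rate was shown to be the capacity, nonconstructively, in [20]; the explicit code of [16] has rate $1/3$.

## V. Coalitions That Communicate

Suppose now that $U_1$ and $U_2$ first run an interactive protocol on their shares, exchanging at most $\ell$ bits. The set $T$ and the tampering functions may depend on the transcript $\Pi$. Let $O_u$ be $\mathsf{same}$ if the linear reconstruction returns the original codeword, and the decoder's output otherwise. The scheme needs no modification; see Appendix F.

**Theorem 3.** *For the scheme of Theorem 2 and every such attack, there is a distribution that does not depend on $u$ and is within distance $6\cdot2^{\ell-k^c}$ of $(\Pi,O_u)$ for every $u$.*

Thus privacy and non-malleability hold together when the coalitions exchange up to $k^c/2$ bits.

## VI. Concluding Remarks

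A single code of rate approaching one makes every linear scheme of characteristic two non-malleable against joint tampering. For threshold structures, this determines the optimal asymptotic rate, and an efficient scheme attains it.

Three questions remain. Our tools are binary, so we do not cover schemes that are linear only in odd characteristic. We allow two unauthorized coalitions, and do not treat three or more whose views cannot be merged into two unauthorized sets; some attacks of that kind are handled at vanishing rate in [10]. Finally, our error is $2^{-k^c}$. An error of $2^{-\Omega(k)}$ at every fixed rate below one would require stronger versions of Lemmas 1 and 2.

## Appendix A: Proof of Proposition 1

Let $U$ be unauthorized. The support of $\mathrm{Sh}(z,\xi)_U$ does not depend on $z$, and it contains zero when $z=0$. Hence, for every $z$, we can choose $\xi_U(z)$ with $\mathrm{Sh}(z,\xi_U(z))_U=0$.

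Split $Z=Z_1+Z_2$ as in an additive attack. With $\xi$ uniform and independent, put
$$c=\mathrm{Sh}(0,\xi)+\mathrm{Sh}(Z_1,\xi_{U_2}(Z_1))+\mathrm{Sh}(Z_2,\xi_{U_1}(Z_2)).$$
By linearity, $c$ is a sharing of $Z$ with uniform randomness independent of $Z$. Moreover, $c_{U_1}$ is a function of $(\xi,Z_1)$, and $c_{U_2}$ is a function of $(\xi,Z_2)$.

Since $\mathrm{Rec}_T$ is a sum of linear functions of the individual shares, the reconstructed word has the form $f_1(\xi,Z_1)+f_2(\xi,Z_2)$. This is an additive attack with shared randomness $\xi$. Replacing $\mathsf{same}$ by $u$ in its outcome gives exactly the decoder's output. ∎

## Appendix B: Proof of Lemma 1

We use the following result of [18], which refines Trevisan's construction [23].

> Let $0<\gamma\le1$ and $\eta>0$. For sources of length $n'$ and min-entropy at least $(1+\gamma)m'$, there is a polynomial-time strong extractor with $m'$ output bits, error $\eta$, and seed length $O(\gamma^{-1}\log^2(n'/\eta))$, provided that $\gamma m'$ exceeds a constant multiple of the seed length. It is linear for every fixed seed.

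Take $n'=m_W$, $m'=m_V$, $\gamma=1/\lambda$, and $\eta=2^{-\lambda-3}$. The seed has length $O(\lambda^3)$, and we pad it to length $\sigma$. The proviso holds because $\gamma m'\ge\lambda^4$.

A nonsurjective linear map sends the uniform source to a distribution at distance at least $1/2$ from uniform. Hence at most a fraction $2\eta$ of the seeds give nonsurjective maps. Replace these maps by a coordinate projection. The error becomes at most $3\eta$.

The values of $L(W)$ having probability less than $\eta2^{-b}$ have total probability at most $\eta$. Conditioned on any other value, $W$ has min-entropy at least $m_W-b-\lambda-3\ge(1+\gamma)m_V$. The total distance is therefore at most $4\eta\le2^{-\lambda}$. ∎

## Appendix C: Proof of Lemma 2

We use the following result of Chattopadhyay and Li [11, arXiv version, Sections 2 and 4], with their permutation taken to be the identity.

> There are $\delta>0$ and, for large $N$, a polynomial-time function $\mathrm{nm}$ from $\mathbb F_2^N\times\mathbb F_2^N$ to $\lfloor N^\delta\rfloor$ bits with the following property. Let $X_1,X_2$ be independent, each with min-entropy at least $N-N^\delta$. Let $(X_1',X_2')$ be the sum of a function of $X_1$ and a function of $X_2$. Suppose that $X_1'\ne X_1$ always, or that $X_2'\ne X_2$ always. Then $(\mathrm{nm}(X_1,X_2),\mathrm{nm}(X_1',X_2'))$ is within $2^{-N^\delta}$ of the same pair with its first entry replaced by an independent uniform string.

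The property survives truncation of the output to $r$ bits. Write $\eta=2^{-N^\delta}$.

Put $\psi_1=Y_1+(X_1,0)$ and $\psi_2=Y_2+(0,X_2)$. Then $K'\ne\mathsf{same}$ exactly when $\psi_1\ne\psi_2$. Apply a uniformly random linear map $\mathbb F_2^N\to\mathbb F_2^\rho$ to each of the two halves of $\psi_i$, and call the result $H\psi_i$. By averaging, some choice of the map satisfies
$$\Pr[\psi_1\ne\psi_2,\ H\psi_1=H\psi_2]\le2^{-\rho}.$$

Partition $\mathcal R$ into at most $2^{4\rho}$ rectangles according to $(H\psi_1,H\psi_2)$. Consider a rectangle on which the two values differ. One fixed half of $Y_1+Y_2$ differs from the corresponding half of $(X_1,X_2)$ throughout it. If both sides of the rectangle have density at least $\eta$, the quoted result applies to the uniform distribution on it. Otherwise the rectangle has probability less than $\eta$.

Consequently, for every set $\mathcal K\subseteq\mathbb F_2^r$,
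$$\big|\Pr[\mathcal R,\mathrm{nm}(X_1,X_2)=\kappa,K'\in\mathcal K]-2^{-r}\Pr[\mathcal R,K'\in\mathcal K]\big|\le2^{-\rho}+(2^{4\rho}+1)\eta.\tag{8}$$
This proves (2) for $\kappa'\ne\mathsf{same}$, because $\eta\le2^{-5\rho}$.

Next apply the quoted result on $\mathcal R$ to the tampering that adds a fixed nonzero vector to $X_1$. It gives
$$\big|\Pr[\mathcal R,\mathrm{nm}(X_1,X_2)=\kappa]-2^{-r}\Pr[\mathcal R]\big|\le\eta,$$
and this bound is trivial if a side of $\mathcal R$ has density below $\eta$. Subtracting (8) with $\mathcal K=\mathbb F_2^r$ proves (2) for $\kappa'=\mathsf{same}$. ∎

## Appendix D: Proof of Lemma 3

Kollár, Rónyai, and Szabó [19, Theorem 3.3] proved the following.

> Let $a_{ij},b_j$, $i,j\in[d]$, be elements of a field, with $a_{ij}\ne a_{ij'}$ whenever $j\ne j'$. Then the system $\prod_{i=1}^d(x_i-a_{ij})=b_j$, $j\in[d]$, has at most $d!$ solutions.

Take distinct $a_1,\dots,a_d\in\mathbb F_{q^d}$, and substitute $x_i=x^{q^{i-1}}$ and $a_{ij}=a_j^{q^{i-1}}$. It follows that at most $d!$ elements $x$ satisfy $x+a_j\in S$ for all $j$.

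Let $p$ be the probability in the lemma, and let $V_1^{(1)},\dots,V_1^{(d)}$ be independent copies of $V_1$. By Jensen's inequality,
$$p^d\le\Pr\big[V_2\in\mathcal L_2,\ \text{and }V_1^{(j)}\in\mathcal L_1,\ V_1^{(j)}+V_2\in S\text{ for all }j\big].$$
Two given copies take the same value in $\mathcal L_1$ with probability at most $\theta$. If all the copies are distinct, at most $d!$ values of $V_2$ qualify, and each has probability at most $\theta$. Therefore
$$p^d\le\Big(\tbinom d2+d!\Big)\theta\le2d^d\theta.\qquad∎$$

## Appendix E: Proof of Theorem 1

It remains to prove the error bound (7). Fix an attack $(f_1,f_2)$ and a message $u$. Put $v=\varphi(u)$ and $\theta=2^{-\lambda}$.

*Three experiments.* Write the additive shares of (4) as
$$Z_1=(W_1,\ X_1+A_1,\ A_2,\ \tau_1),\qquad Z_2=(W_2,\ A_1,\ X_2+A_2,\ \tau_2).$$
The tuple $(W_1,A_1,A_2,\tau_1)$ is uniform and independent of $Z$. We fix $A_1,A_2$ throughout and average the resulting distributions $\mathcal D$ at the end. Then
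$$f_i(Z_i)=(W_i',Y_i,\tau_i'),\qquad Y_i\in\mathbb F_2^{2N},$$
is a function of $(W_i,X_i,\tau_i)$.

Put $V_i=E_sW_i$ and $\beta_i=\tau_i+h_\alpha(W_i)$, so that $\beta_1+\beta_2=\beta$. For the analysis only, draw an independent uniform $\gamma\in\mathbb F_{2^\lambda}$. Define
$$\Lambda=(X_1,X_2,K,\beta_1,\beta_2,\gamma),\qquad e_i=(X_i,\alpha,\beta_i,\gamma).$$
Attacker $i$'s output is a function of $(W_i,e_i)$.

We compare three distributions of $(\Lambda,W_1,W_2)$. In each, $X_1,X_2,\beta_1,\gamma$ are independent and uniform, and $\beta_2=\beta+\beta_1$.

- $\mathsf P_u$ is the actual experiment. Here $K=\mathrm{nm}(X_1,X_2)$, the value $V_1$ is uniform and independent of $\Lambda$, and $V_2=v+V_1$. Given these, $W_1,W_2$ are independent and uniform on $E_s^{-1}(V_1)$ and $E_s^{-1}(V_2)$.
- $\mathsf P_{\rm mid}$ has the same distribution of $\Lambda$, but $W_1,W_2$ are uniform and independent of each other and of $\Lambda$.
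- $\mathsf P_{\rm id}$ is the same as $\mathsf P_{\rm mid}$, except that $K$ is uniform and independent of $X_1,X_2,\beta_1,\gamma$. Thus $X_1,X_2,W_1,W_2,s,\alpha,\beta_1,\beta_2,\gamma$ are all independent and uniform.

The last two do not depend on $u$. In all three, define $K'$ by (1).

*Two reports from each attacker.* Let $D_i=W_i+W_i'$. The first report is
$$J_i=(Y_i,G_i),\qquad G_i=\big(h_\alpha(D_i)+\tau_i+\tau_i',\ h_\gamma(D_i)\big).$$
It is a function of $(W_i,e_i)$. When $K'=\mathsf{same}$, the decoder's tag test passes exactly when the first entries of $G_1$ and $G_2$ agree.

The second report $R_i$ is empty when $K'=\mathsf{same}$. Otherwise write $K'=(s',\alpha',\beta')$ and put
$$V_i'=E_{s'}W_i',\qquad\Gamma_i=h_{\alpha'}(W_i')+\tau_i'.$$
The decoder then tests whether $\Gamma_1+\Gamma_2=\beta'$ and inverts $\varphi$ at $V_1'+V_2'$.

Hold $(e_i,K')$ fixed, and let $W_i$ be uniform among all words that give the observed $J_i$. Let $\pi_i$ be the resulting distribution of $V_i'$. Call a value *heavy* if its $\pi_i$-probability is at least $\theta$, and *light* otherwise.

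Give each heavy value its own bin. Scan the light values in a fixed order, closing a bin whenever its mass reaches $\theta$. Every light bin has mass below $2\theta$, and there are at most $2^\lambda+1$ bins in all. The bins are determined by $(e_i,J_i,K')$. Set
$$R_i=(\Gamma_i,\ \text{index of the bin containing }V_i').$$
The pair $(J_i,R_i)$ takes at most $2^b$ values.

We shall compare the reports on a coset with the reports on the whole space.

- With $e_i$ fixed, let $\Delta_i$ be the distance between the distributions of $J_i$ when $W_i$ is uniform on $E_s^{-1}(V_i)$ and when it is uniform on $\mathbb F_2^{m_W}$.
- With $(e_i,K')$ fixed, let $\Delta_i^+$ be the distance between the two corresponding conditional distributions of $R_i$, given the observed $J_i$.

Both numbers are functions of the *view*
$$\mathcal V_i=(W_i,X_i,K,\beta_i,\gamma,K',G_{3-i}).$$

**Lemma 4.** *The distributions of $\mathcal V_i$ under $\mathsf P_{\rm mid}$ and $\mathsf P_{\rm id}$ are within distance $\theta$.*

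*Proof.* Take $i=1$, and fix $W_1,W_2,\beta_1,\gamma$. These are independent of $(X_1,X_2,K)$ in both experiments. Any event concerning $\mathcal V_1$ is a disjoint union, over $(\kappa,\kappa',g)$, of events
$$\{X_1\in\mathcal A_{\kappa,\kappa',g},\ G_2=g,\ K=\kappa,\ K'=\kappa'\}.$$
With the constant $\kappa$ substituted for $K$, the string $Y_1$ is a function of $X_1$, and $(Y_2,G_2)$ is a function of $X_2$. The probabilities of this event in the two experiments are therefore the two terms in (2). The total difference is at most
$$2^r(2^r+1)\,2^{2\lambda}\cdot5\cdot2^{-\rho}\le\theta.$$
For $i=2$, fix $\beta_2$ instead of $\beta_1$. It too is uniform and independent of $(X_1,X_2,K)$. ∎

**Lemma 5.** *For $i=1,2$, the following hold.*

1. *The distributions of $\mathcal V_i$ under $\mathsf P_u$ and $\mathsf P_{\rm id}$ are within $3\theta$.*
2. *$\mathsf E_u\Delta_i\le2\theta$ and $\mathsf E_u\Delta_i^+\le5\theta$.*
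3. *The distributions of $(\Lambda,W_i,J_{3-i},R_{3-i})$ under $\mathsf P_u$ and $\mathsf P_{\rm mid}$ are within $7\theta$.*

*Proof.* Under $\mathsf P_{\rm id}$, fix all the independent variables except $W_i$ and $s$. Then $K'$ depends on $W_i$ only through $J_i$, and $(J_i,R_i)$ is a function of $W_i$ that does not involve $s$. By Lemma 1, the distributions of $(J_i,R_i)$ on a random coset and on the whole space are within $\theta$ on average.

The distance between two marginals is at most the distance between the joint distributions. The average distance between the conditionals is at most twice that distance. Hence
$$\mathsf E_{\rm id}\Delta_i\le\theta,\qquad\mathsf E_{\rm id}\Delta_i^+\le2\theta.\tag{9}$$

Since $E_s$ is surjective and $V_i$ is uniform, $(\Lambda,W_i)$ has the same distribution under $\mathsf P_u$ and $\mathsf P_{\rm mid}$. The number $\Delta_i$ is a function of this pair. Lemma 4 and (9) therefore give $\mathsf E_u\Delta_i\le2\theta$.

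Given $(\Lambda,W_1)$, the word $W_2$ is uniform on a coset under $\mathsf P_u$, and on the whole space under $\mathsf P_{\rm mid}$. So the two distributions of $(\Lambda,W_1,J_2)$ are within $\mathsf E_u\Delta_2\le2\theta$. This triple determines $\mathcal V_1$, and Lemma 4 yields the first claim for $i=1$. The case $i=2$ is symmetric. The first claim and (9) then give $\mathsf E_u\Delta_i^+\le5\theta$.

Finally, $(\Lambda,W_1,J_2)$ determines $K'$. Given this triple, the distributions of $R_2$ in the two experiments are at distance $\Delta_2^+$. Appending $R_2$ thus adds at most $\mathsf E_u\Delta_2^+\le5\theta$ to the distance. The same argument applies with the indices exchanged. ∎

*Forgery under the original key.* Let $\mathcal E_1$ be the event that $K'=\mathsf{same}$, the tag test passes, and $D_1\ne D_2$. Let $\mathcal E_1'$ be the same event with $D_1\ne D_2$ replaced by $h_\gamma(D_1)\ne h_\gamma(D_2)$. Since $\gamma$ is independent of the attack, (3) gives
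$$\mathsf P_u(\mathcal E_1)\le\mathsf P_u(\mathcal E_1')+m_W\theta.$$
The event $\mathcal E_1'$ is determined by $\mathcal V_1$, so $\mathsf P_u(\mathcal E_1')\le\mathsf P_{\rm id}(\mathcal E_1')+3\theta$.

Under $\mathsf P_{\rm id}$, the pads $\beta_1,\beta_2$ make $(W_1,W_2,X_1,X_2,\tau_1,\tau_2)$ independent of $\alpha$. Once this tuple is fixed, $\mathcal E_1'$ requires $h_\alpha$ to take a fixed value on the fixed nonzero word $D_1+D_2$. Applying (3) again,
$$\mathsf P_u(\mathcal E_1)\le(2m_W+3)\theta.\tag{10}$$

*Two light contributions.* Let $\mathcal E_2$ be the event that $K'\ne\mathsf{same}$, both $V_1'$ and $V_2'$ are light, and $V_1'+V_2'\in S$. Under $\mathsf P_u$, condition on $(\Lambda,V_1,J_1,J_2)$. This fixes $K'$ and the bins, and it leaves $W_1,W_2$ independent. Hence $V_1',V_2'$ are conditionally independent.

Call a light bin *exceptional* if its conditional probability exceeds $4\theta$. Its $\pi_i$-mass is then less than half of its conditional probability. The exceptional bins of attacker $i$ therefore have total conditional probability at most $2\Delta_i^+$. Every other light value has conditional probability at most $4\theta$. Lemmas 3 and 5 give
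$$\mathsf P_u(\mathcal E_2)\le20\theta+2d(4\theta)^{1/d}.\tag{11}$$

*The simulator.* Define $\widetilde O$ as follows.

- If $K'=\mathsf{same}$, it is $\mathsf{same}$ when the tag test passes and $\bot$ otherwise.
- If $K'\ne\mathsf{same}$ and both $V_1',V_2'$ are light, it is $\bot$.
- In all other cases, it is $\mathrm{Dec}(Z')$.

Under $\mathsf P_u$, we have $\widetilde O=O_u$ outside $\mathcal E_1\cup\mathcal E_2$. Let $\mathcal D$ be the distribution of $\widetilde O$ under $\mathsf P_{\rm mid}$. It does not depend on $u$.

Let $\mathcal H$ be the event that $K'\ne\mathsf{same}$, $V_1'$ is heavy, and $V_2'$ is light. A report reveals whether the corresponding value is heavy, and it reveals the value itself when it is. Hence, for any set $\mathcal T$ of outcomes,

- $\{\widetilde O\in\mathcal T\}\cap\mathcal H$ is determined by $(\Lambda,W_2,J_1,R_1)$, and
- $\{\widetilde O\in\mathcal T\}\setminus\mathcal H$ is determined by $(\Lambda,W_1,J_2,R_2)$.

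Two applications of the third claim of Lemma 5 give
$$|\mathsf P_u(\widetilde O\in\mathcal T)-\mathcal D(\mathcal T)|\le14\theta.$$
Adding (10) and (11) proves (7). ∎

## Appendix F: Proof of Theorem 3

Put $\epsilon=2^{-k^c}$. Use the representation of Appendix A, and fix $\xi$ and the attackers' random coins. The protocol is then deterministic on $(Z_1,Z_2)$. It has at most $2^\ell$ transcripts, and each transcript $\pi$ occurs on a rectangle $\mathcal A_1\times\mathcal A_2$. On that rectangle, the reconstructed word is $f_1(Z_1)+f_2(Z_2)$ for some functions $f_1,f_2$ depending on $\pi$.

Consider the additive attack in which attacker $i$ outputs $f_i(Z_i)$ if $Z_i\in\mathcal A_i$, and a fresh uniform word otherwise. Outside the rectangle the decoder receives a uniform word, so the outcome differs from $\bot$ with probability at most $\epsilon$. By Theorem 1, for every set $\mathcal T$ not containing $\bot$, the probability
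$$\Pr[\Pi=\pi,\ O_u\in\mathcal T]$$
varies by at most $3\epsilon$ between any two secrets.

Repeat this argument with $f_1,f_2$ equal to the identity and $\mathcal T=\{\mathsf{same}\}$. It shows that $\Pr[\Pi=\pi]$ also varies by at most $3\epsilon$. By complementation, the displayed probability varies by at most $6\epsilon$ for every $\mathcal T$.

Sum over the transcripts and average over the fixed randomness. The distribution of $(\Pi,O_u)$ for $u=0$ is then within $6\cdot2^\ell\epsilon$ of the distribution for every other secret. ∎
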